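\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title{Stable varieties and Ackermann's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the boundedness theorem of Alexeev and Hacon--McKernan--Xu, for every $n$ and $v$ there is an integer $r(n,v)$ such that $r(n,v)K_X$ is Cartier and very ample for every stable variety $X$ of dimension $n$ and volume $v$. We prove that $r(n,v)$ has no primitive recursive upper bound, even for $v=1$: There are normal stable $n$-folds of volume $1$ whose Cartier index is at least $A(n-\lceil\log_2 n\rceil-3)$, where $A$ is Ackermann's function. In each fixed dimension $n\ge 3$, the largest index grows with the volume at least like level $n+1$ of the Ackermann hierarchy, in which level $3$ is the tower function.

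The same lower bounds hold for the number of connected components of the moduli space of stable varieties. We also construct klt $n$-folds with ample canonical class whose volume exceeds $1$ by less than $1/A(n-\lceil\log_2 n\rceil-3)$.
\end{abstract}

\section{Introduction}

Suppose we write $1$ as a sum of $m$ unit fractions. How large can a denominator be? A good strategy is to take at each step the largest unit fraction that leaves a positive remainder, and to close the sum with the last term:
\begin{equation*}
1=\frac12+\frac13+\frac17+\frac1{43}+\frac1{1806}.
\end{equation*}
The last denominator is doubly exponential in $m$, and Curtiss~\cite{curtiss} proved that one cannot do better.

This is the simplest instance of a question in algebraic geometry. If we give $m\ge 4$ points of $\PP^1$ the coefficients $1-1/b_1,\ldots,1-1/b_m$, then the log canonical divisor has degree $m-2-\sum 1/b_i$. Thus, fixing the degree bounds the denominators, although the bound is large.

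We work over the complex numbers. A \emph{stable variety} is a projective semi-log canonical variety $X$ whose canonical class $K_X$ is ample. These are the varieties parametrized by the compact moduli spaces of Koll\'ar, Shepherd-Barron and Alexeev (see~\cite{kollar}). The \emph{volume} of a stable $n$-fold $X$ is the rational number $K_X^n$. Its \emph{index} $\ind(X)$ is the least $r\ge 1$ for which $rK_X$ is Cartier, and its \emph{Hilbert function} is $t\mapsto\chi(X,\OO_X(tK_X))$. The Hilbert function is constant on each connected component of the moduli space.

Alexeev~\cite{alexeev} for surfaces, and Hacon, McKernan and Xu~\cite{HMXmoduli} in general, proved that the stable varieties of given dimension $n$ and volume $v$ form a bounded family. Hence, there is an integer $r(n,v)$ such that $r(n,v)K_X$ is Cartier and very ample for all of them, and their moduli space has finitely many components. For curves one can take $r(1,v)=3$. In higher dimensions the proofs rest on chain conditions, and they leave open the problem of bounding $r(n,v)$ explicitly. Hacon, McKernan and Xu draw attention to the lack of such a bound in their survey~\cite[Section~1.2]{HMXsurvey}.

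\subsection{Our results}

We show that no bound for $r(n,v)$ can be written with exponentials, towers, or any other primitive recursive functions. The \emph{Ackermann hierarchy} is given by
\begin{equation*}
A_1(k)=2k,\qquad A_{j+1}(k)=A_j^{(k)}(1),
\end{equation*}
where $f^{(k)}$ is the $k$-th iterate of $f$. Thus, $A_2(k)=2^k$, $A_3(k)$ is a tower of $k$ twos, and $A_4(k)$ is obtained by applying the tower function $k$ times. \emph{Ackermann's function} is $A(n)=A_n(n)$.

\begin{thm}\label{thm_one}
Let $n\ge 11$, and let $n'=n-\lceil\log_2 n\rceil-3$.
\begin{enumerate}
\item There exist $A(n')$ normal stable $n$-folds of volume $1$ with pairwise different Hilbert functions, each of index at least $A(n')$.
\item There exists a klt stable $n$-fold $X$ with $1<K_X^n<1+1/A(n')$.
\end{enumerate}
In particular, no primitive recursive function of $n$ bounds $r(n,1)$, or the number of connected components of the moduli space of stable $n$-folds of volume $1$.
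\end{thm}

Theorem~\ref{thm_one} is a consequence of the following result, which is already meaningful in low dimensions.

\begin{thm}\label{thm_fixed}
Let $n\ge 3$ and $k\ge 1$, and let $v$ be a rational number with denominator $q$ such that
\begin{equation}\label{eq_v}
v\ge n2^n\bigl(k+2q^2+16^n\bigr).
\end{equation}
\begin{enumerate}
\item There exist $A_{n+1}(k)$ irreducible stable $n$-folds of volume $v$ with pairwise different Hilbert functions, each of index at least $A_{n+1}(k)$.
\item If $n\ge 4$, there exist $A_n(k)$ normal stable $n$-folds of volume $v$ with pairwise different Hilbert functions, each of index at least $A_n(k)$.
\item If $n\ge 4$, there exists a klt stable $n$-fold $X$ with $v<K_X^n<v+1/A_n(k)$.
\end{enumerate}
\end{thm}

For example, for every large integer $v$ there is a stable threefold of volume $v$ and index at least $A_4(\lfloor v/25\rfloor)$.

\paragraph{Explicit birational geometry} The standard extreme examples in this area have doubly exponential behavior, and they are built from the sequence $2,3,7,43,\ldots$ above. Esser, Totaro and Wang~\cite{ETW} constructed smooth varieties of general type whose volume is doubly exponentially small in the dimension. Totaro~\cite{totaro} constructed klt stable $n$-folds of volume less than $2^{-2^n}$, which he conjectures to have minimum volume. Since $\ind(X)^nK_X^n$ is an integer, their index is at least doubly exponential in $n$. We know of no published examples in which the index at a fixed volume grows faster than a fixed tower of exponentials in the dimension. In the positive direction, Rana and Urz\'ua~\cite{RU} gave effective bounds for T-singularities on non-rational stable surfaces.

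The volumes of stable $n$-folds satisfy the descending chain condition~\cite{alexeev,HMXacc}, so every $v$ is followed by an interval that contains no volume. The last items of our theorems show how short this interval can be. Accumulation of volumes from below has been studied by Alexeev and Liu~\cite{AL}, who found iterated accumulation points of every finite order, and by Shao~\cite{shao}, who used a toric construction to find accumulation points of infinite order.

\paragraph{The construction} We start from a known calculation, which appears in the introduction of~\cite{HMXmoduli} and, in related forms, in~\cite{AL,shao}. Blow up a node of a reduced boundary curve with coprime weights $(a,b)$, and leave the exceptional curve out of the boundary. Then the volume drops by $1/(ab)$. More generally, if we extract several toric divisors over one point, the volume drops by the normalized volume of a union of simplices.

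We show that one such union, in dimension $r+1$, can do the work of many unions in dimension $r$. The smaller the union is, the more of them it can hold. Hence, if we expand $1$ greedily as a sum of such volumes, each extra dimension iterates the growth obtained in the previous one. Nested iteration of this kind is familiar from the Ackermannian bounds for Dickson's lemma and for chains of polynomial ideals (McAloon~\cite{mcaloon}, Moreno Soc\'ias~\cite{moreno}). Here we face two further constraints. The sum must be exact, since the volume is prescribed. And all weight vectors must be primitive, since otherwise we would obtain a pair with fractional boundary instead of a variety.

\paragraph{Organization of this paper} Section~\ref{sec_basic} introduces weight systems and an operation for combining them. Section~\ref{sec_background} recalls what we need about fast-growing sequences. Section~\ref{sec_lower} contains the combinatorial construction, which uses no algebraic geometry. In Section~\ref{sec_geometry} we turn weight systems into stable varieties and prove both theorems. Section~\ref{sec_discussion} lists some remaining questions.

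\section{Basic results}\label{sec_basic}

We write $\N=\{0,1,2,\ldots\}$, and we denote by $|w|$ the sum of the coordinates of a vector $w$.

A \emph{weight system} in dimension $r$ is a finite nonempty set $V\subset\Q_{>0}^r$. We call $V$ \emph{primitive} if each of its vectors has integer coordinates with greatest common divisor $1$. For $u\in\R_{\ge 0}^r$ let $g_V(u)=\min_{w\in V}\langle w,u\rangle$. The \emph{covolume} of $V$ is
\begin{equation*}
c(V)=r!\,\vol\{u\in\R_{\ge0}^r: g_V(u)<1\}.
\end{equation*}
We write $V\preceq W$ if $g_V\le g_W$ everywhere on $\R_{\ge0}^r$.

\begin{obs}\label{obs_basic}
We have $c(\{w\})=1/(w_1\cdots w_r)$, and $c(\lambda V)=\lambda^{-r}c(V)$ for $\lambda\in\Q_{>0}$. If some vector of $V$ is coordinatewise at most every vector of $W$, then $V\preceq W$.
\end{obs}

Let $a_1>\cdots>a_m$ be positive integers. We define their \emph{steps} by
\begin{equation*}
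\eps_1=\frac1{a_1},\qquad \eps_j=\frac1{a_j}-\frac1{a_{j-1}}\quad\text{for $2\le j\le m$.}
\end{equation*}
Given weight systems $W_1\preceq\cdots\preceq W_m$ in dimension $r$, their \emph{stack} along $a_1,\ldots,a_m$ is the weight system in dimension $r+1$ that consists of all vectors
\begin{equation}\label{eq_stack}
\Bigl(a_j,\ \sum_{i=1}^j a_j\eps_i w^{(i)}\Bigr),\qquad 1\le j\le m,\quad w^{(i)}\in W_i.
\end{equation}
Note that $\sum_{i\le j}a_j\eps_i=1$, so the sum in (\ref{eq_stack}) is a convex combination. In particular, the stack contains $(a_1,w)$ for every $w\in W_1$.

\begin{lem}[Stacking lemma]\label{lem_stack}
The stack $V$ satisfies $c(V)=\sum_{j=1}^m\eps_jc(W_j)$.
\end{lem}

\begin{proof}
Let $g_i=g_{W_i}$. A point $(x,u)\in\R_{\ge0}\times\R_{\ge0}^r$ satisfies $g_V(x,u)<1$ if and only if
\begin{equation*}
x<\max_{1\le j\le m}\ \sum_{i=1}^j\eps_i(1-g_i(u)).
\end{equation*}
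Since $g_1\le\cdots\le g_m$, the positive summands come first. Hence, this condition is equivalent to $x<\sum_{i=1}^m\eps_i\max(0,1-g_i(u))$. By the homogeneity of $g_i$,
\begin{equation*}
\int_{\R_{\ge 0}^r}\max(0,1-g_i(u))\,du=\int_0^1\vol\{g_i<\xi\}\,d\xi=\frac{c(W_i)}{r!}\int_0^1\xi^r\,d\xi=\frac{c(W_i)}{(r+1)!}.\qedhere
\end{equation*}
\end{proof}

For example, the stack of $\{2\}$ and $\{5\}$ along $3,1$ is $\{(3,2),(1,4)\}$, and its covolume is $\frac13\cdot\frac12+\frac23\cdot\frac15=\frac3{10}$.

In order to obtain normal varieties we will need one more property. A vector $w\in\Q_{\ge0}^r$, $r\ge 2$, is \emph{balanced} if
\begin{equation*}
\max(w_1,\ldots,w_{r-1})=w_{r-1}\le w_r\le 2w_{r-1}.
\end{equation*}
A weight system is balanced if all its vectors are.

\begin{obs}\label{obs_balanced}
The balanced vectors are closed under positive linear combinations. Each of them satisfies $|w|\le(r+1)w_{r-1}$.
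\end{obs}

Balanced vectors will come from integers with closely spaced divisors. Call a positive integer $N$ \emph{dense} if for every real $\xi\in[1,2N]$ it has a divisor in $[\xi/2,\xi]$. For instance, $1$ is dense.

\begin{lem}\label{lem_dense}
Let $N$ be dense. Then $NR$ is dense for every integer $1\le R\le 2N$. Furthermore, $N=bb'$ for some integers $b\le b'\le 2b$.
\end{lem}

\begin{proof}
For $\xi\le 2N$ we use a divisor of $N$. For $2N<\xi\le 2NR$ we have $\xi/R\in[1,2N]$, and we use $R$ times a divisor of $N$. For the second claim, take a divisor of $N$ in $\bigl[\sqrt{N/2},\sqrt{2N}\bigr]$. The complementary divisor lies in the same interval.
\end{proof}

\section{Background on fast-growing sequences}\label{sec_background}

Each function $A_j$ is increasing on the positive integers and satisfies $A_j(k)>k$. The function $A$ is increasing, and it eventually exceeds every primitive recursive function (see e.g.~Rose~\cite{rose}).

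\emph{Sylvester's sequence} $\sigma_0,\sigma_1,\sigma_2,\ldots=2,3,7,\ldots$ and its partial products $y_0,y_1,y_2,\ldots=1,2,6,\ldots$ are defined by
\begin{equation*}
y_\tau=\sigma_0\cdots\sigma_{\tau-1},\qquad \sigma_\tau=y_\tau+1.
\end{equation*}
For $\tau\ge p$ we have $y_p\mid y_\tau$ and $\sigma_\tau\equiv1\pmod{y_p}$. In particular, the numbers $\sigma_\tau$ are pairwise coprime. We also have $y_\tau>\tau$ and $y_{\tau+j}\ge y_\tau^{2^j}$. Summing a geometric series gives, for every integer $C\ge 1$,
\begin{equation}\label{eq_sylvester}
1-\Bigl(\frac{y_\tau}{y_{\tau+1}}\Bigr)^C=\sum_{i=1}^C\frac{y_\tau}{\sigma_\tau^i}.
\end{equation}
The case $C=1$ is the greedy step from the Introduction. We will use a larger $C$, so that the denominator of each remainder has many spare factors.

\begin{obs}\label{obs_dense}
The number $y_\tau^e\sigma_\tau^i$ is dense for all $e\ge1$ and $i\ge0$.
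\end{obs}

This follows by repeated application of Lemma~\ref{lem_dense}, since $\sigma_j\le 2y_j$ for all $j$.

\section{Lower bounds: Admissible weight systems}\label{sec_lower}

In this section we construct a few primitive weight systems whose covolumes add up to $1-1/M$ for an enormous integer $M$. Fix $\ell\in\{1,2\}$ and $n\ge\ell+2$. The case $\ell=1$ gives the faster growth, and the case $\ell=2$ gives balanced systems.

A vector of $r\ge\ell$ positive integers is \emph{$p$-admissible} if its first $r-\ell$ coordinates are congruent to $1$ modulo $y_p$, its last $\ell$ coordinates are divisible by $y_p$, and, in case $\ell=2$, it is balanced. A weight system is $p$-admissible if all its vectors are.

\begin{lem}\label{lem_admissible}
Let $p<p'$, and let each of $a_1>\cdots>a_m$ be the product of a subset of $\{\sigma_p,\ldots,\sigma_{p'-1}\}$. Let $W_1\preceq\cdots\preceq W_m$ be $p'$-admissible systems in dimension $r$. Then their stack along $a_1,\ldots,a_m$ is $p$-admissible. If $r>\ell$ then it is also primitive.
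\end{lem}

\begin{proof}
Each $a_j$ divides $y_{p'}/y_p$, so $\eps_iy_{p'}\in y_p\Z$ for every $i$. Let $\theta=(1,\ldots,1,0,\ldots,0)\in\Z^r$, with $\ell$ zeros. Each $w^{(i)}$ in (\ref{eq_stack}) belongs to $\theta+y_{p'}\Z^r$. Therefore,
\begin{equation}\label{eq_congruence}
\sum_{i=1}^ja_j\eps_iw^{(i)}\in\theta+a_jy_p\Z^r.
\end{equation}
Together with $a_j\equiv1\pmod{y_p}$, this gives the required congruences.

If $\ell=2$, then the vector (\ref{eq_congruence}) is balanced by Observation~\ref{obs_balanced}. Its last two coordinates are positive multiples of $a_j$, so it stays balanced when we put $a_j$ in front. Finally, if $r>\ell$ then the first coordinate of (\ref{eq_congruence}) is coprime to $a_j$.
\end{proof}

\subsection{The recursive construction}

Let
\begin{equation*}
C=2n^2,\qquad C_d=n^2+(d+1)n\quad\text{for $1\le d\le n-\ell$.}
\end{equation*}
Note that $C_d\le C$.

\begin{lem}\label{lem_main}
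Let $1\le d\le n-\ell$, $p\ge1$, $\kappa\ge C$, and $s\ge p+(d+1)\kappa$ be integers. Let $N\le y_s^C$ be a positive multiple of $y_s^{C_d}$. Then there exist an integer $t\ge s+nA_{d+1}(\kappa)$ and a $p$-admissible system $V$ in dimension $d+\ell$ such that
\begin{equation*}
c(V)=\frac1N\Bigl(1-\Bigl(\frac{y_s}{y_t}\Bigr)^C\Bigr).
\end{equation*}
Furthermore, some vector of $V$ has all its coordinates at most $2N$, and if $d\ge2$ then $V$ is primitive.
\end{lem}

\begin{proof}
For $\tau\ge s$ let $N_\tau=N(y_\tau/y_s)^C$. Then $N_\tau$ is a multiple of $y_\tau^{C_d}$, and $N_\tau\le y_\tau^C$. The covolume we want is $1/N_s-1/N_t$. We use induction on $d$.

\medskip\noindent\emph{The case $d=1$.} Let $t=s+n2^\kappa$. By (\ref{eq_sylvester}),
\begin{equation*}
\frac1{N_s}-\frac1{N_t}=\sum_{\tau=s}^{t-1}\sum_{i=1}^C\frac1{M_{\tau,i}},\qquad\text{where }M_{\tau,i}=\frac{N_\tau\sigma_\tau^i}{y_\tau}.
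\end{equation*}
List the numbers $M_{\tau,i}$ in lexicographic order of $(\tau,i)$ as $M_1,\ldots,M_m$, where $m=Cn2^\kappa$. We have $M_{j+1}\ge y_sM_j$ for all $j$, because
\begin{equation*}
\frac{M_{\tau,i+1}}{M_{\tau,i}}=\sigma_\tau>y_\tau,\qquad \frac{M_{\tau+1,1}}{M_{\tau,C}}=\frac{y_\tau\sigma_{\tau+1}}{y_{\tau+1}}>y_\tau.
\end{equation*}

Since $Cn\le\kappa^2\le2^\kappa$, we have $m\le4^\kappa\le2^{s-p}$. Hence, we can choose $a_1>\cdots>a_m$ among the products of subsets of $\{\sigma_p,\ldots,\sigma_{s-1}\}$. Their steps $\eps_j$ are positive multiples of $y_p/y_s$, so $2/y_s\le\eps_j\le1$. Let $h_j=\eps_jM_j$. Then
\begin{equation}\label{eq_double}
h_{j+1}\ge2M_j\ge2h_j.
\end{equation}
If $M_j=M_{\tau,i}$, then
\begin{equation*}
h_j=y_s^2\cdot y_\tau^{C_1-4}\sigma_\tau^i\cdot R,\qquad\text{where }R=(\eps_jy_\tau)\Bigl(\frac{y_\tau}{y_s}\Bigr)^2\frac{N_\tau}{y_\tau^{C_1}}.
\end{equation*}
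Here $R$ is a positive integer, and $R\le y_\tau^{C-C_1+3}\le y_\tau^{C_1-4}$, since $2C_1-C=4n\ge7$. By Observation~\ref{obs_dense} and Lemma~\ref{lem_dense}, $h_j/y_s^2$ is a dense integer.

If $\ell=1$, let $W_j=\{h_j\}$. If $\ell=2$, use Lemma~\ref{lem_dense} to write $h_j=b_jb_j'$, where $b_j\le b_j'\le2b_j$ are multiples of $y_s$, and let $W_j=\{(b_j,b_j')\}$. In the latter case (\ref{eq_double}) gives
\begin{equation*}
b_j^2\le h_j\le h_{j+1}/2\le b_{j+1}^2,\qquad (b'_j)^2\le2h_j\le h_{j+1}\le(b'_{j+1})^2.
\end{equation*}
Hence, in both cases $W_1\preceq\cdots\preceq W_m$ are $s$-admissible, and $\eps_jc(W_j)=1/M_j$. Let $V$ be their stack along $a_1,\ldots,a_m$. It has the desired covolume by Lemma~\ref{lem_stack}, and it is $p$-admissible by Lemma~\ref{lem_admissible}. The coordinates of its vector with $j=1$ are at most $\max(a_1,h_1)$, and we have $a_1\le y_s\le N$ and $h_1\le M_1=N\sigma_s/y_s\le2N$.

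\medskip\noindent\emph{The case $d\ge2$.} Let $p'=p+\kappa$ and $r=d-1+\ell$, so $r\le n-1$. Let $a_j=\sigma_{p'-j}$ for $1\le j\le\kappa$, with steps $\eps_j$. Define $\kappa_1=\kappa$ and $\kappa_{j+1}=A_d(\kappa_j)$. We will choose integers $s=s_1<s_2<\cdots<s_{\kappa+1}$ with
\begin{equation}\label{eq_room}
s_j\ge p'+d\kappa_j,
\end{equation}
together with $p'$-admissible systems $W_1,\ldots,W_\kappa$ in dimension $r$. For $j=1$, (\ref{eq_room}) holds by assumption.

Given $s_j$, let
\begin{equation*}
\lambda_j=\sigma_{s_j-1},\qquad N'_j=\eps_jN_{s_j}/\lambda_j^r.
\end{equation*}
Both $\eps_jy_{s_j}$ and $y_{s_j}/\lambda_j$ are integers, and $C_d-1-r\ge C_{d-1}$. Hence, $N'_j$ is a multiple of $y_{s_j}^{C_{d-1}}$. Also, $N'_j\le N_{s_j}\le y_{s_j}^C$. Therefore, the induction hypothesis applies with parameters $d-1,p',\kappa_j,s_j,N'_j$. It yields an integer
\begin{equation}\label{eq_next}
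s_{j+1}\ge s_j+n\kappa_{j+1},
\end{equation}
which again satisfies (\ref{eq_room}), and a $p'$-admissible system $U_j$. Let $W_j=\lambda_jU_j$. Since $\lambda_j\equiv1\pmod{y_{p'}}$, this system is also $p'$-admissible. By Observation~\ref{obs_basic},
\begin{equation}\label{eq_telescope}
\eps_jc(W_j)=\frac{\eps_j}{\lambda_j^rN'_j}\Bigl(1-\Bigl(\frac{y_{s_j}}{y_{s_{j+1}}}\Bigr)^C\Bigr)=\frac1{N_{s_j}}-\frac1{N_{s_{j+1}}}.
\end{equation}

The purpose of the factors $\lambda_j$ is to put the systems in order. Some vector of $W_j$ has all its coordinates at most
\begin{equation}\label{eq_small}
2\lambda_jN'_j\le2N_{s_j}\le y_{s_j}^{C+1}.
\end{equation}
On the other hand, (\ref{eq_next}) gives $s_{j+1}-1\ge s_j+C$, so all coordinates of all vectors of $W_{j+1}$ are at least $\lambda_{j+1}>y_{s_j}^{2^C}$. Hence, $W_j\preceq W_{j+1}$ by Observation~\ref{obs_basic}.

Let $V$ be the stack of $W_1,\ldots,W_\kappa$ along $a_1,\ldots,a_\kappa$, and let $t=s_{\kappa+1}$. By Lemma~\ref{lem_stack} and (\ref{eq_telescope}) we have $c(V)=1/N_s-1/N_t$. By Lemma~\ref{lem_admissible}, $V$ is $p$-admissible and primitive. It has a vector with coordinates at most $2N$, by (\ref{eq_small}) for $j=1$ and the inequality $a_1\le y_s\le N$. Finally,
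\begin{equation*}
t-s\ge n\kappa_{\kappa+1}=nA_d^{(\kappa)}(\kappa)\ge nA_{d+1}(\kappa).\qedhere
\end{equation*}
\end{proof}

\subsection{Expansions of 1}

By using $k$ systems instead of one, we gain one more level of the hierarchy.

\begin{cor}\label{cor_expansion}
For every $k\ge1$ there exist an integer $s\ge A_{n-\ell+2}(k)$ and a list of fewer than $k+5n^5$ primitive weight systems in dimension $n$, all of them balanced if $\ell=2$, whose covolumes add up to $1-y_s^{-C}$.
\end{cor}

\begin{proof}
Let $s_1=1+nC$. By (\ref{eq_sylvester}),
\begin{equation*}
1-y_{s_1}^{-C}=\sum_{\tau=0}^{s_1-1}\sum_{i=1}^C\frac1{y_\tau^{C-1}\sigma_\tau^i}.
\end{equation*}
There are $Cs_1=2n^2+4n^5<5n^5$ terms, and their denominators are dense. By Lemma~\ref{lem_dense}, each term is the covolume of a primitive balanced system $\{(1,\ldots,1,b,b')\}$.

Now let $d=n-\ell\ge2$, $\kappa_1=C$, and $\kappa_{j+1}=A_{d+1}(\kappa_j)$. Suppose we have $s_j\ge1+n\kappa_j$. Apply Lemma~\ref{lem_main} with $p=1$, $\kappa=\kappa_j$, $s=s_j$, and $N=y_{s_j}^C$. We obtain $s_{j+1}\ge s_j+n\kappa_{j+1}$ and a primitive $1$-admissible system of covolume $y_{s_j}^{-C}-y_{s_{j+1}}^{-C}$. After $k$ such steps we reach $s=s_{k+1}\ge A_{d+1}^{(k)}(C)\ge A_{d+2}(k)$.
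\end{proof}

\section{Results on stable varieties}\label{sec_geometry}

\subsection{Background}

We follow Koll\'ar and Mori~\cite{KM} for log canonical (lc) and klt pairs, and Cox, Little and Schenck~\cite{CLS} for toric varieties. A reduced equidimensional variety $X$ is \emph{semi-log canonical} if it is $S_2$, it has at worst nodes in codimension one, $K_X$ is $\Q$-Cartier, and the normalization of $X$ together with its conductor divisor is an lc pair.

Let $\rho\colon X'\to T$ be a finite surjective morphism of normal varieties, and suppose that $K_{X'}+\Theta'=\rho^*(K_T+\Theta)$. Then $(X',\Theta')$ is lc, or klt, if and only if $(T,\Theta)$ is~\cite[Proposition~5.20]{KM}. We also use the following two results.

\begin{thm}[{Fujino~\cite[Corollary~1.9]{fujino}}]\label{thm_fujino}
If $X$ is a stable variety and $t\ge2$, then $\chi(X,\OO_X(tK_X))=h^0(X,\OO_X(tK_X))$.
\end{thm}

\begin{thm}[{Totaro~\cite[Theorem~2.1]{totaro}}]\label{thm_totaro}
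For every $j\ge2$ there is a klt stable $j$-fold of volume $1/Q$, where $Q$ is an integer larger than $2^{2^j}$.
\end{thm}

\subsection{From weight systems to varieties}

The goal of this subsection is the following lemma.

\begin{lem}[Realization lemma]\label{lem_realize}
Let $V_1,\ldots,V_m$ be primitive weight systems in dimension $n\ge3$, and let $a>m$ be an integer. Then there is an irreducible stable $n$-fold $X$ with
\begin{equation*}
K_X^n=n2^na-2\sum_{i=1}^mc(V_i)
\end{equation*}
that has the following properties.
\begin{enumerate}
\item If $V_m=\{w\}$, then $\ind(X)^{n-1}\ge w_1\cdots w_n/2$.
\item If $V_m=\{w\}$ and $1\le t\le|w|$, then
\begin{equation*}
h^0(X,\OO_X(tK_X))+\#\{u\in\N^n:\langle w,u\rangle<t\}
\end{equation*}
depends only on $n,a,t$ and $V_1,\ldots,V_{m-1}$.
\item If all $V_i$ are balanced, then $X$ is normal, and there are klt stable $n$-folds whose volumes converge to $K_X^n$.
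\end{enumerate}
\end{lem}

The variety $X$ will be a double cover of a blow-up $T$ of $Y=\PP^1\times\PP^{n-1}$. Let $x$ be an affine coordinate on $\PP^1$, and let $z_1,\ldots,z_n$ be homogeneous coordinates on $\PP^{n-1}$. We write sections of line bundles as polynomials in $x,z_2,\ldots,z_n$, by setting $z_1=1$. For $1\le i\le m$ let $P_i$ be the point $x=i$, $z_2=\cdots=z_n=0$. All these points lie on $Z=\{z_{n-1}=z_n=0\}$.

For each $i$ and each $w\in V_i$, consider the monomial valuation at $P_i$ that gives the coordinates $x-i,z_2,\ldots,z_n$ the weights $w$. Let $\mathcal V$ be the set of these valuations. We call this the \emph{plain case}.

For the last assertion of the lemma we also need a \emph{perturbed case}, which we treat simultaneously. In it, all $V_i$ are balanced, we fix an integer $b\ge1$, and we add to $\mathcal V$ the monomial valuation along $Z$ with weight vector $w_\infty=(0,\ldots,0,b,b+1)$. Note that $w_\infty$ is primitive and balanced.

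\paragraph{The blow-up} Let $\II_t\subset\OO_Y$ be the ideal sheaf defined by the conditions $\nu(f)\ge t$ for $\nu\in\mathcal V$. Near $P_i$ it is generated by the monomials in $x-i,z_2,\ldots,z_n$ whose exponents lie in $t\Pi$, where
\begin{equation*}
\Pi=\{u\in\R_{\ge0}^n:\langle w,u\rangle\ge1\text{ for all }w\in V_i\}.
\end{equation*}
In the perturbed case we also impose $\langle w_\infty,u\rangle\ge1$, and near the other points of $Z$ there is a similar description with this inequality alone.

Let $\pi\colon T=\Proj_Y\bigoplus_{t\ge 0}\II_t\to Y$. Locally over $Y$, this is the toric morphism given by the normal fan of $\Pi$ (see~\cite[Chapter~7]{CLS}). Hence, $T$ is normal and projective. The rays of the fan are the coordinate rays, together with those weight vectors that define facets of $\Pi$. Thus, the exceptional prime divisors $E_\nu$ correspond to some of the valuations $\nu\in\mathcal V$. Since the weight vectors are primitive, $\nu$ is exactly the order of vanishing along $E_\nu$. Denote by $|\nu|$ the sum of the weights of $\nu$, and let $E=\sum E_\nu$. Then
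\begin{equation}\label{eq_KT}
K_T=\pi^*K_Y+\sum(|\nu|-1)E_\nu,
\end{equation}
and $\Pi$ is the polyhedron of the divisor $-E$. It follows that $-E$ is $\Q$-Cartier and $\pi$-ample, that $\pi_*\OO_T(-tE)=\II_t$ for all $t\ge 0$, and that $\II_t\OO_T=\OO_T(-tE)$ for all sufficiently divisible $t$. In the perturbed case, the last equality shows that the support of $E$ is $\pi^{-1}(Z)$.

Let $H$ be a divisor of bidegree $(a,2)$ on $Y$, and let $D=\pi^*H-E$.

\begin{lem}\label{lem_ample}
The divisor $D$ is ample. In the plain case, for all $t\ge1$,
\begin{equation}\label{eq_count}
h^0(T,\OO_T(tD))=(ta+1)\binom{2t+n-1}{n-1}-\sum_{i=1}^m\#\{u\in\N^n:g_{V_i}(u)<t\},
\end{equation}
and $D^n=n2^{n-1}a-\sum c(V_i)$. In the perturbed case, $D^n$ tends to this value as $b\to\infty$.
\end{lem}

\begin{proof}
Fix $t\ge 1$. Call $\beta=(\beta_2,\ldots,\beta_n)\in\N^{n-1}$ \emph{allowed} if we are in the plain case, or if $b\beta_{n-1}+(b+1)\beta_n\ge t$. Let $\alpha_i(\beta)$ be the least $\alpha\in\N$ with $g_{V_i}(\alpha,\beta)\ge t$, and let $f_\beta=\prod_i(x-i)^{\alpha_i(\beta)}$. All weights in $V_i$ are at least $1$. Hence, $\alpha_i(\beta)\le t$, and $f_\beta=1$ whenever $|\beta|\ge t$. A polynomial $\sum_\beta\varphi_\beta(x)z^\beta$ belongs to $\II_t$ if and only if only allowed exponents $\beta$ occur in it, and $f_\beta\mid\varphi_\beta$ for each of them.

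We claim that $\II_t\otimes\OO_Y(tm,t)$ is globally generated. Every allowed $\beta$ with $|\beta|>t$ is coordinatewise at least some allowed $\beta'$ with $|\beta'|=t$, as we see by decreasing the coordinates $\beta_{n-1},\beta_n$ last. Hence, where $z_1\neq0$, the sheaf is generated by the sections $\varphi(x)z^\beta$ with $\beta$ allowed, $|\beta|\le t$, $f_\beta\mid\varphi$, and $\deg\varphi\le tm$. (This includes the points with $x=\infty$, since $\deg f_\beta\le tm$.) Where $z_j\ne0$ for some $j\ge2$, the ideal $\II_t$ is generated by the allowed monomials in $z_{n-1},z_n$ of degree at most $t$. Multiplying them by powers of $z_j$, we obtain allowed monomials of degree exactly $t$, for which $\varphi$ is unrestricted. This proves the claim.

Therefore, $\pi^*\OO_Y(m,1)-E$ is nef. It is also $\pi$-ample, and $D$ is obtained from it by adding the pullback of the ample class $\OO_Y(a-m,1)$. Hence, $D$ is ample.

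The above description of $\II_t$ also gives
\begin{equation*}
h^0(T,\OO_T(tD))=\sum_{\substack{\beta\text{ allowed}\\|\beta|\le2t}}\Bigl(ta+1-\sum_{i=1}^m\alpha_i(\beta)\Bigr),
\end{equation*}
where each summand lies between $1$ and $ta+1$. In the plain case this is (\ref{eq_count}), and we get $D^n$ by dividing by $t^n/n!$ and letting $t\to\infty$. In the perturbed case at most $(t/b+1)^2(2t+1)^{n-3}$ summands are missing, which changes $D^n$ by $O(b^{-2})$.
\end{proof}

\paragraph{The branch divisor} Let $L=H-K_Y$, which has bidegree $(a+2,n+2)$.

\begin{lem}\label{lem_branch}
There is a divisor $B\in|2L|$ with a component of multiplicity one, such that $(Y,\frac12B)$ is lc and $\nu(B)=2|\nu|$ for all $\nu\in\mathcal V$. If all $V_i$ are balanced, then $B$ can be taken reduced, and smooth outside $Z$.
\end{lem}

\begin{proof}
Let $\Delta=\sum_{i=1}^m\{x=i\}+\sum_{j=2}^n\{z_j=0\}$. This divisor has simple normal crossings, and $\nu(\Delta)=|\nu|$ for all $\nu\in\mathcal V$. Define
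\begin{equation*}
\mathfrak a=\begin{cases}\OO_Y(-2\Delta)+(z_{n-1},z_n)^{2n+2},&\text{if all $V_i$ are balanced;}\\ \OO_Y(-2\Delta),&\text{otherwise.}\end{cases}
\end{equation*}
In both cases $\nu(\mathfrak a)=2|\nu|$, because a balanced vector satisfies $(2n+2)w_{n-1}\ge2|w|$ by Observation~\ref{obs_balanced}. The sheaf $\mathfrak a\otimes\OO_Y(2L)$ is globally generated, since $2L$ has bidegree $(2a+4,2n+4)$ and $2L-2\Delta$ has bidegree $(2a+4-2m,6)$. Let $B$ be the divisor of a general section. Then $\nu(B)=\nu(\mathfrak a)$ for all $\nu\in\mathcal V$.

Take a log resolution $\mu$ of $\mathfrak a$ and $\Delta$, on which $\mathfrak a$ becomes the ideal of a divisor $F$. Then $F\le2\mu^*\Delta$. By Bertini's theorem, $\mu^*B=F+G$, where $G$ is smooth and meets $F$ and the exceptional divisors transversally. Since $(Y,\Delta)$ is lc and $\frac12F\le\mu^*\Delta$, the pair $(Y,\frac12B)$ is lc.

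In the balanced case $\mathfrak a$ is trivial outside $Z$. Hence, $B$ is smooth outside $Z$, and it is reduced because $Z$ has codimension two. In the other case $B-2\Delta$ is a general very ample divisor. Either way, $B$ has a component of multiplicity one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_realize}]
Let $B_T$ be the strict transform of $B$, and consider the Weil divisor $L_T=\pi^*L-\sum|\nu|E_\nu$. By Lemma~\ref{lem_branch} and (\ref{eq_KT}),
\begin{equation}\label{eq_classes}
B_T\sim2L_T,\qquad K_T+L_T\sim D,\qquad K_T+\tfrac12B_T+E=\pi^*\bigl(K_Y+\tfrac12B\bigr).
\end{equation}
Hence, $(T,\frac12B_T+E)$ is lc. Since $E$ is effective and $\Q$-Cartier, $(T,\frac12B_T)$ is lc as well. In the perturbed case it is even klt. Indeed, removing $E$ strictly increases the discrepancy of every divisor with center in $\pi^{-1}(Z)$, and outside $\pi^{-1}(Z)$ both $T$ and $B_T$ are smooth.

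Let
\begin{equation*}
\rho\colon X=\Spec_T\bigl(\OO_T\oplus\OO_T(-L_T)\bigr)\to T
\end{equation*}
be the double cover defined by $B_T$. Both summands are reflexive, so $X$ is $S_2$. It is reduced and irreducible, since $B_T$ has a component of multiplicity one. Let $T^\circ$ be the smooth locus of $T$, and note that the complement of $\rho^{-1}(T^\circ)$ has codimension at least two. All multiplicities of $B_T$ are at most $2$. Hence, over $T^\circ$ the cover is locally given by $\zeta^2=f^2g$ with $fg$ squarefree. Therefore, $X$ has at worst nodes in codimension one, and $X$ is normal if $B$ is reduced.

Over $T^\circ$, adjunction gives $\omega_X\cong\rho^*\OO_T(K_T+L_T)\cong\rho^*\OO_T(D)$. By the $S_2$ property it follows that $\OO_X(tK_X)\cong\rho^*\OO_T(tD)$ whenever $tD$ is Cartier, and that for all $t$,
\begin{equation}\label{eq_push}
\rho_*\OO_X(tK_X)\cong\OO_T(tD)\oplus\OO_T(tD-L_T).
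\end{equation}
Hence, $K_X$ is $\Q$-Cartier and ample, and $K_X^n=2D^n$.

The normalization $X'$ of $X$ is given over $T^\circ$ by $(\zeta/f)^2=g$, and its conductor divisor $\Theta'$ is given by $f=0$. By the Hurwitz formula, $K_{X'}+\Theta'$ is the pullback of $K_T+\frac12B_T$. Therefore, $(X',\Theta')$ is lc, and $X$ is a stable variety. In the perturbed case $X=X'$ is klt. Together with Lemma~\ref{lem_ample}, this proves the volume formula and item~(3).

Now suppose we are in the plain case and $V_m=\{w\}$. Over $P_m$, the map $\pi$ is the weighted blow-up with weights $w$. Its exceptional divisor $E_m$ is disjoint from the others, so
\begin{equation*}
D^{n-1}\cdot E_m=(-E_m)^{n-1}\cdot E_m=\frac1{w_1\cdots w_n}.
\end{equation*}
(The last equality is also the case $m=1$ of Lemma~\ref{lem_ample}.) Let $S\subset X$ be a prime divisor that maps onto $E_m$. It does so with degree $1$ or $2$, so $0<K_X^{n-1}\cdot S\le2/(w_1\cdots w_n)$. But $\ind(X)^{n-1}K_X^{n-1}\cdot S$ is an integer. This proves item~(1).

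For item~(2) we use (\ref{eq_push}). The sections of
\begin{equation*}
tD-L_T=\pi^*(tH-L)-\sum(t-|\nu|)E_\nu
\end{equation*}
are the sections of $tH-L$ that vanish to order at least $t-|\nu|$ along each $E_\nu$. For $t\le|w|$ the divisor $E_m$ imposes no condition, so this space does not depend on $w$. The sections of the other summand are counted by (\ref{eq_count}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm_fixed}}

Let $\ell=1$ for item~(1), and let $\ell=2$ for items~(2) and~(3). Take the integer $s\ge A_{n-\ell+2}(k)$ and the list of systems given by Corollary~\ref{cor_expansion}. Their covolumes add up to $1-1/M$, where $M=y_s^{2n^2}$.

We first adjust the list to the prescribed volume. Let
\begin{equation*}
a=\Bigl\lceil\frac{v+2}{n2^n}\Bigr\rceil,\qquad R=\frac{n2^na-v-2}2.
\end{equation*}
Then $0\le R<n2^{n-1}$, and $2qR$ is an integer. Hence, $R=R_1+R_2/(2q^2)$ for some integers $0\le R_1<n2^{n-1}$ and $0\le R_2<2q^2$. Append to the list $R_1$ copies of $\{(1,\ldots,1)\}$ and $R_2$ copies of $\{(1,\ldots,1,q,2q)\}$. These systems are primitive and balanced.

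Next, we close the sum with one last system $\{w^e\}$ of covolume $1/M$. We have one choice for each of the $s$ numbers $e\in\{\sigma_0,\ldots,\sigma_{s-1}\}$, namely
\begin{equation*}
w^e=\begin{cases}(1,\ldots,1,\ e^2,\ M/e^2),&\text{if $\ell=1$;}\\ (1,\ldots,1,\ e^2,\ \sqrt M/e,\ \sqrt M/e),&\text{if $\ell=2$.}\end{cases}
\end{equation*}
Since $e\mid y_s$, the last $\ell$ coordinates are integers larger than $y_s^2+1$. Since $n\ge\ell+2$, the first coordinate is $1$. Hence, $w^e$ is primitive, and it is balanced if $\ell=2$.

By (\ref{eq_v}), the length $m$ of the list satisfies
\begin{equation*}
m<k+5n^5+n2^{n-1}+2q^2\le k+2q^2+16^n<a.
\end{equation*}
Therefore, Lemma~\ref{lem_realize} gives an irreducible stable $n$-fold $X_e$, which is normal if $\ell=2$, of volume $n2^na-2(1+R)=v$. We have $\ind(X_e)^{n-1}\ge M/2\ge y_s^{n-1}$, so $\ind(X_e)\ge y_s>s$.

Let $e<e'$ be two of our choices, and let $t=e^2+1$. Then $2\le t\le\min(|w^e|,|w^{e'}|)$. The points $u\in\N^n$ with $\langle w^{e'},u\rangle<t$ are those that are supported on the first $n-\ell-1$ coordinates and satisfy $|u|\le e^2$. For $w^e$ we get the same points and exactly one more, the $(n-\ell)$-th unit vector. By Lemma~\ref{lem_realize}(2) and Theorem~\ref{thm_fujino}, the Hilbert functions of $X_e$ and $X_{e'}$ differ at $t$. This proves items~(1) and~(2).

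For item~(3) we omit the last system. By Lemma~\ref{lem_realize}(3), there are klt stable $n$-folds with volumes arbitrarily close to $v+2/M$. Since $0<2/M<1/s\le1/A_n(k)$, we are done.\qed

\subsection{Proof of Theorem~\ref{thm_one}}

Let $j=n-n'=\lceil\log_2n\rceil+3$, and note that $n'\ge4$. By Theorem~\ref{thm_totaro} there is a klt stable $j$-fold $W$ of volume $1/Q$, with $Q>2^{8n}$ an integer. Let $v=Q/\binom nj$. Then $v>2^{7n}$, and the denominator $q$ of $v$ is at most $2^n$. Hence,
\begin{equation*}
n'2^{n'}\bigl(n'+2q^2+16^{n'}\bigr)\le2^{2n}\cdot2^{4n+1}<v,
\end{equation*}
so Theorem~\ref{thm_fixed} applies in dimension $n'$ with $k=n'$.

If $X$ is a normal stable $n'$-fold, then $X\times W$ is a normal stable $n$-fold, which is klt if $X$ is klt. Its volume is $\binom njK_X^{n'}/Q=K_X^{n'}/v$. Thus, item~(2) follows from Theorem~\ref{thm_fixed}(3).

For item~(1) we let $X$ range over the $A(n')$ varieties of Theorem~\ref{thm_fixed}(2). The products $X\times W$ have volume $1$. By restricting to the fiber over a smooth point of $W$, we see that $\ind(X)$ divides $\ind(X\times W)$. The Hilbert function of $X\times W$ is the product of those of $X$ and $W$, and the latter is positive for all large $t$, since $K_W$ is ample. The Hilbert function of $X$ is a polynomial on each residue class modulo $\ind(X)$. Hence, two different such functions differ at arbitrarily large $t$, and so the products still have pairwise different Hilbert functions.

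Finally, $n'\ge n/2$ for large $n$. If a primitive recursive function $f$ satisfied $f(n)\ge A(n')$ for all $n\ge 11$, then we would have $f(2n)\ge A(n)$ for all large $n$, which is impossible.\qed

\section{Discussion}\label{sec_discussion}

All our results are lower bounds. They leave room for a primitive recursive upper bound in each fixed dimension, and we expect Theorem~\ref{thm_fixed} to give the correct level.

\begin{conj}
For every $n\ge3$ there is a constant $c_n$ such that every stable $n$-fold of integer volume $v$ has index at most $A_{n+1}(c_nv)$.
\end{conj}

For klt varieties we have shown that the gaps between volumes are Ackermannian, but we have not shown this for the index at a prescribed integer volume. The perturbation that makes our examples klt changes the volume by an amount that we do not know how to restore exactly.

We also make no claim that our examples are smoothable. It is possible that much smaller bounds hold on those components of the moduli space that contain smooth varieties.

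Finally, there is an integer $m$, depending only on $n$, such that $|mK_X|$ defines a birational map for every normal stable $n$-fold $X$~\cite[Theorem~1.3]{HMXacc}. By Theorem~\ref{thm_fixed}(2), for $n\ge4$ the multiple needed for an embedding grows with the volume at least like $A_n$. Thus, the Ackermannian growth in fixed dimension arises in the passage from birational boundedness to boundedness.

\end{document}
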